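\documentclass[11pt]{amsart}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\EEE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (#2).\ }

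\begin{document}

\title[Almost sure well-posedness at every positive regularity]{Almost sure well-posedness for the nonlinear Schr\"odinger equation at every positive regularity on $\TTT^d$, $\RRR^d$ and $\SSS^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the nonlinear Schr\"odinger equation is almost surely locally well-posed for the randomization of an arbitrary $H^s$ function, for every $s>0$, every dimension and every odd power. On tori the condition on $s$ is sharp up to the endpoint. The proof uses no dispersion, and it covers semilinear systems with any smooth nonlinearity and any translation invariant skew-adjoint linear part of finite order.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the torus $\TTT^d$, the Euclidean space $\RRR^d$ or the sphere $\SSS^d$, and let $p\geq3$ be odd. The subject of this paper is the nonlinear Schr\"odinger equation (NLS)
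\begin{equation}\label{NLS}
\begin{cases}
iu_t+\Delta u=\rho|u|^{p-1}u,\qquad \rho=\pm1,\qquad x\in X,\\
u(0,x)=\phi^\omega(x).
\end{cases}
\end{equation}
The datum is obtained from an arbitrary $\phi\in H^s(X)$ by the usual randomization in each geometry \cite{BT,BOP,BL}:
\begin{align}
\phi^\omega&=\sum_{n\in\ZZZ^d}g_n(\omega)\widehat\phi(n)e^{in\cdot x}&&\text{on }\TTT^d,\label{RT}\\
\phi^\omega&=\sum_{n\in\ZZZ^d}g_n(\omega)\chi(-i\nabla-n)\phi&&\text{on }\RRR^d,\label{RR}\\
\phi^\omega&=\sum_{n\geq0}\frac{\|\Pi_n\phi\|_{L^2}}{\sqrt{\dim\mathcal H_n}}\sum_ig_{n,i}(\omega)e_{n,i}&&\text{on }\SSS^d.\label{RS}
\end{align}
In \eqref{RT} and \eqref{RR} the $g_n$ are independent, have mean zero, and satisfy $\|g_n\|_{L^q(\Omega)}\leq C\sqrt q$ for $q\geq 2$. Gaussians and random signs are both allowed. The integer translates of $\chi\in C_c^\infty$ form a partition of unity. In \eqref{RS}, $\Pi_n$ projects onto the space $\mathcal H_n$ of spherical harmonics of degree $n$, the $e_{n,i}$ form an orthonormal basis of it, and the $g_{n,i}$ are independent standard complex Gaussians. We write $\phi_N^\omega$ for the partial sum over $\langle n\rangle\leq N$.

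\begin{remark}
Gaussian randomization brings no gain of Sobolev regularity \cite{BT}. It does place $\phi^\omega$ in the H\"older space $C^\sigma$ for $0<\sigma<s$. This alone does not allow one to solve \eqref{NLS}, because $e^{it\Delta}$ is unbounded on H\"older spaces.
\end{remark}

The deterministic theory is governed by the scaling exponent $s_c=\frac d2-\frac2{p-1}$. On $\RRR^d$ the problem is locally well-posed in the sub-critical and critical regimes $s\geq\max(s_c,0)$ \cite{CW}. In the super-critical regime $0<s<s_c$ it exhibits norm inflation \cite{CCT}. Bourgain \cite{B96} and Burq-Tzvetkov \cite{BT} discovered that random data can be treated below the deterministic threshold. Since then a basic question has been how far down one can go.

On tori this question has mostly been studied for Gaussian data with $\widehat\phi(n)=\langle n\rangle^{-s-d/2}$. Nahmod-Staffilani \cite{NS} went below $s_c$ for the quintic equation on $\TTT^3$. Yue \cite{Y}, whose paper is our starting point, treated the cubic equation on $\TTT^d$, $d\geq3$, with a gain over $s_c$ between $\frac17$ and $\frac14$ of a derivative. Deng-Nahmod-Yue \cite{DNY2} then reached all $s>-\frac1{p-1}$ for the renormalized equation when $(d,p)\ne(1,3)$. Luo \cite{L} went below $s_c$ for non-algebraic powers. For such data the mass of each dyadic shell is evenly spread among its frequencies, which is far from true for a general $\phi\in H^s$.

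General $\phi$ have been studied mainly on $\RRR^d$; see \cite{BOP,BOP2,DLM,SSW}. For the cubic equation, the best range that we know in general dimension is $s>\max(\frac{d-3}4,\frac{d-4}2)$, $d\geq3$, due to Casteras-F\"oldes-Uraltsev \cite{CFU}. It covers all $s>0$ when $d=3$, but it never gains more than one derivative over $s_c$. On spheres, Burq-Camps-Sun-Tzvetkov \cite{BCST} reached all positive regularities for the cubic equation on $\SSS^2$ with power law variances.

We show that for general data the threshold $s>0$ suffices, whatever the dimension and the power.

\begin{thm}[Main Theorem]\label{Main}
Let $X$ be $\TTT^d$, $\RRR^d$ or $\SSS^d$ with $d\geq1$, let $p\geq3$ be odd, let $0<\sigma<s$, and let $\phi\in H^s(X)$. There are $r,\delta_0>0$, depending on $\phi$ only through its norm, such that for $0<\delta<\delta_0$ the following hold with probability at least $1-e^{-1/\delta^r}$.
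\begin{enumerate}
\item[(i)] The problem has a solution $u\in C([-\delta,\delta];H^s\cap C^\sigma)$.
\item[(ii)] It is the only solution in $L^\infty([-\delta,\delta];L^2\cap L^\infty)$.
\item[(iii)] The smooth solutions $u_N$ with data $\phi_N^\omega$ all exist on $[-\delta,\delta]$, and they converge to $u$ in $C([-\delta,\delta];L^2\cap C^\sigma)$.
\end{enumerate}
\end{thm}

No negative $s$ can be allowed.

\begin{thm}\label{Sharp}
Let $X=\TTT^d$, $d\geq2$, $p=3$, and let the $g_n$ be standard complex Gaussians. There is $\phi\in\bigcap_{s<0}H^s$ such that, almost surely, there are $N_j\to\infty$ and $t_j\to0$ with
\[
\Big|\int_{\TTT^d}u_{N_j}(t_j,x)\,dx\Big|\longrightarrow\infty .
\]
\end{thm}

Wick ordering and the gauge transform of \cite{Y} multiply $u_N$ by a unimodular function of time, so they do not remove this divergence. On $\RRR^d$ the proof of Theorem \ref{Main} also gives a global result.

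\begin{thm}\label{Scat}
Let $X=\RRR^d$, $d\geq3$, let $p\geq3$ be odd and $0<\sigma<s$. There are $r,\varepsilon_0>0$ such that, if $\|\phi\|_{H^s}\leq\varepsilon\leq\varepsilon_0$, then with probability at least $1-e^{-1/\varepsilon^r}$ the conclusions \textup{(i)--(iii)} hold on the whole time axis and $e^{-it\Delta}u(t)$ converges in $H^s$ as $t\to\pm\infty$.
\end{thm}

\begin{remark}
For the power law data of \cite{Y}, the theorem of \cite{DNY2} goes lower than ours. Theorem \ref{Sharp} shows that this is a property of those particular data. We leave the endpoint $s=0$ open. Theorem \ref{Main} cannot be made global in this generality, since Gaussian data can blow up with positive probability even for a defocusing NLS on a torus \cite{OAI}.
\end{remark}

We derive Theorem \ref{Main} from a statement about general systems. From now on, either $X=\RRR^d$ and $G=\RRR^d$ acts by translations, or $X$ is a compact Riemannian manifold of dimension $d$ on which a compact connected Lie group $G$ acts transitively by isometries. Consider
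\begin{equation}\label{SYS}
\partial_tu=Lu+F(u),\qquad u(t):X\to\RRR^\kappa .
\end{equation}
Here $F$ is smooth and $F(0)=0$. The operator $L$ is skew-adjoint on $L^2(X;\RRR^\kappa)$, commutes with $G$, and is bounded from $H^\nu$ to $L^2$ for some integer $\nu$. Solutions are understood through Duhamel's formula. The data are the \emph{admissible series} of Definition \ref{Adm}, which include \eqref{RT}--\eqref{RS}.

\begin{thm}\label{Gen}
Let $0<\sigma<s$ and let $\phi^\omega$ be an admissible series of regularity $s$. Almost surely there is $\delta>0$ such that \textup{(i)--(iii)} hold for \eqref{SYS}. If $F$ is a polynomial, they hold for a given small $\delta$ with probability at least $1-e^{-1/\delta^r}$, for some $r>0$.
\end{thm}

\begin{remark}
A wave equation $\partial_t^2u-\Delta u=Q(u,\partial_tu,\nabla u)$, with $Q$ smooth and $Q(0)=0$, is a system \eqref{SYS} for $(u,\partial_tu,\nabla u)$. It is therefore almost surely locally well-posed for randomized data in $H^s\times H^{s-1}$, for all $s>1$ and all $d$. For $Q=|\nabla u|^2$ on $\RRR^3$, Bringmann \cite{Br} obtained $s\geq1.984$.
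\end{remark}

Let us describe the proof on $\TTT^d$. We add the frequencies of the datum block by block. What we carry from one block to the next is an $L^\infty$ bound on the first $J$ derivatives of the flow map, in the directions of the plane waves that have not yet been added. Suppose the frequencies up to $K$ are in place. Three facts close the induction.
\begin{itemize}
\item By a Khintchine inequality, the bound makes the $l$-th Taylor term in the next random block roughly of size $K^{-sl}$ in $L^\infty$.
\item By the energy inequality, $L^\infty$ bounds up to order $J$ give $L^2$ bounds up to order $2J$.
\item The derivatives are sums of a few plane waves whose amplitudes have frequency $K^{O(1)}$, however high the frequencies of the directions are. Passing from $L^2$ to $L^\infty$ therefore costs a fixed power of $K$.
\end{itemize}
This loss is paid only once between the orders $J$ and $2J$, so it is absorbed when $J$ is large.

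Several ingredients come from earlier work. Linearizing around the solution with low frequency data, which is independent of the next block, is the idea of Bringmann \cite{Br} and Deng-Nahmod-Yue \cite{DNY1}. Expansions of high order are used in \cite{BOP2,DNY2,CFU}. Deng-Ionescu-Pusateri \cite{DIP} feed $L^\infty$ bounds obtained from randomness into energy estimates. The rapidly growing scales are borrowed from the Nash-Moser method \cite{M}. Treating interacting plane waves without dispersion is classical in the Wiener algebra; see \cite{JMR}. The new point is the closed induction on finitely many derivatives of the flow.

\subsection*{Outline of the paper}
Section 2 defines admissible series and proves the Khintchine inequality. Section 3 introduces the norms. Section 4 collects deterministic facts about the flow. Section 5 contains the induction step, and Section 6 proves Theorems \ref{Gen}, \ref{Main} and \ref{Scat}. Section 7 proves Theorem \ref{Sharp}.

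\section{Probabilistic set up}

Let $D=\dim G\geq d$. Fix a basis $Z_1,\dots,Z_D$ of the Lie algebra of $G$, acting on functions by $Z_if(x)=\frac{d}{d\tau}f(e^{\tau Z_i}x)|_{\tau=0}$. For a word $\alpha$ in the letters $1,\dots,D$, let $Z^\alpha$ be the corresponding product and $|\alpha|$ its length. The $Z_i$ span every tangent space, so $\|f\|_{H^m}\sim\sum_{|\alpha|\leq m}\|Z^\alpha f\|_{L^2}$. They commute with $e^{tL}$. Hence $e^{tL}$ is uniformly bounded on every $H^m$, and by interpolation on $H^s$.

Let $\cA$ be a countable set with a frequency function $|a|\geq1$. For each $a\in\cA$ let $V_a$ be a finite dimensional Euclidean space with an orthogonal representation $\pi_a$ of $G$. Let $\Omega'=\prod_aV_a$ carry the standard Gaussian measure, and denote its points by $\xi'=(\xi'_a)$. This auxiliary space is distinct from the space $\Omega$ of the data. The action $\pi=\prod_a\pi_a$ preserves its measure. For functions on $X\times\Omega'$ put
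\begin{equation}\label{cov}
\cD_iv(x,\xi')=\frac{d}{d\tau}v\big(e^{\tau Z_i}x,\pi(e^{\tau Z_i})\xi'\big)\Big|_{\tau=0}.
\end{equation}

\begin{definition}\label{Adm}
An \emph{admissible series of regularity $s$} is a series
\[
\phi^\omega=\sum_{a\in\cA}c_a\varphi_a(\cdot,\xi_a(\omega)),\qquad c_a\geq0,\qquad\|c\|_s^2:=\sum_a|a|^{2s}c_a^2<\infty,
\]
where $\varphi_a:X\times V_a\to\RRR^\kappa$ is linear in its second variable, and the following hold.
\begin{enumerate}
\item[(A1)] $\#\{a:|a|\leq N\}\leq CN^d$.
\item[(A2)] In $L^2(X\times\Omega')$ we have $\|Z^\alpha\varphi_a\|\leq C_\alpha|a|^{|\alpha|}$ and $\|\cD^\alpha\varph_a\|\leq C_\alpha$ for every $\alpha$.
\item[(A3)] The $\xi_a\in V_a$ are independent. Either they are all standard Gaussian, or $\dim V_a\leq C$, $\EEE\xi_a=0$ and $\|\xi_a\|_{L^q(\Omega)}\leq C\sqrt q$ for all $a$ and $q\geq2$.
\end{enumerate}
The partial sum over $|a|\leq N$ is denoted by $\phi_N^\omega$.
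\end{definition}

\begin{lem}\label{Ex}
The series \eqref{RT}--\eqref{RS} are admissible, with $\|c\|_s\lesssim\|\phi\|_{H^s}$.
\end{lem}
\begin{proof}
Identify $\mathbb C$ with $\RRR^2$ and give the index $n$ the frequency $\langle n\rangle$. On $\TTT^d$ and $\RRR^d$ the $n$-th term is $c_ng_ne^{in\cdot x}f_n(x)$, where $\|f_n\|_{L^2}=1$ and $\widehat{f_n}$ is supported in a fixed ball. Take $V_n=\mathbb C$, $\pi_n(y)=e^{-in\cdot y}$ and $\varphi_n(x,\xi)=\xi e^{in\cdot x}f_n(x)$. Then $\cD^\alpha\varphi_n=\xi e^{in\cdot x}\partial^\alpha f_n$, which gives (A2).

On $\SSS^d$ take $V_n=\mathcal H_n$, $\pi_n(\gamma)\xi=\xi\circ\gamma^{-1}$ and $\varphi_n(x,\xi)=(\dim_{\RRR}\mathcal H_n)^{-1/2}\xi(x)$. Then $\cD_i\varphi_n=0$, and the other conditions are clear.
\end{proof}

The first argument also applies to terms $c_n\operatorname{Re}(g_ne^{in\cdot x}f_n)$ with vector valued $f_n$. This covers the real randomizations used for wave equations.

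Let $\fH$ be a Hilbert space and $q\geq2$. We use two classical inequalities. An $\fH$-valued polynomial $P$ of degree at most $l$ in Gaussian variables satisfies \cite[Chapter 5]{J}
\begin{equation}\label{hyp}
\|P\|_{L^q}\lesssim_lq^{l/2}\|P\|_{L^2}.
\end{equation}
Martingale differences $d_i$ with values in $\fH$ satisfy \cite{Bu}
\begin{equation}\label{burk}
\Big\|\sum_id_i\Big\|_{L^q}\leq q\Big(\sum_i\|d_i\|_{L^q}^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{Khin}
Let $\cB\subset\cA$ be finite and $l\geq1$. There are weights $m_\bb\geq0$, $\bb\in\cB^l$, depending only on $(c_b)_{b\in\cB}$, with $\sum m_\bb\leq1$ and the following property. For all $l$-linear maps $P_\bb:V_{b_1}\times\dots\times V_{b_l}\to\fH$ and all $q\geq2$,
\begin{multline*}
\Big\|\sum_{\bb\in\cB^l}c_{b_1}\cdots c_{b_l}P_\bb(\xi_{b_1},\dots,\xi_{b_l})\Big\|_{L^q(\Omega;\fH)}\\
\lesssim_lq^{3l/2}\|c\|_{\ell^2(\cB)}^l\Big(\sum_\bb m_\bb\|P_\bb(\xi'_{b_1},\dots,\xi'_{b_l})\|_{L^2(\Omega';\fH)}^2\Big)^{1/2}.
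\end{multline*}
\end{lem}
\begin{proof}
Write $Y_\bb=P_\bb(\xi_{b_1},\dots,\xi_{b_l})$. We first claim that
\begin{equation}\label{one}
\|Y_\bb\|_{L^q(\Omega;\fH)}\lesssim_lq^{l/2}\|P_\bb(\xi'_{b_1},\dots,\xi'_{b_l})\|_{L^2(\Omega';\fH)}.
\end{equation}
In the Gaussian case this is \eqref{hyp}. In the other case of (A3), $Y_\bb$ is a polynomial of degree $l$ in a bounded number of real variables. Its coefficients are then bounded by its Gaussian $L^2$ norm, and \eqref{one} follows from H\"older's inequality.

Normalize $\|c\|_{\ell^2(\cB)}=1$ and order $\cB$. A tuple $\bb$ is determined by its distinct values $e_1<\dots<e_n$ together with a surjection $\{1,\dots,l\}\to\{1,\dots,n\}$. There are $O_l(1)$ surjections, so we fix one. Let $k$ be the multiplicity of the largest value $e_n$, and write the sum as $\sum_ec_e^kS_e$, where $S_e$ collects the terms with $e_n=e$.

If $k=1$, then $S_e$ depends only on the $\xi_b$ with $b\leq e$ and is linear in $\xi_e$, so \eqref{burk} applies. If $k\geq2$, we use $c_e^k\leq c_e^2$, the triangle inequality and Cauchy-Schwarz. In both cases
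\[
\Big\|\sum_ec_e^kS_e\Big\|_{L^q}\leq q\Big(\sum_ec_e^2\|S_e\|_{L^q}^2\Big)^{1/2}.
\]
Repeat the argument for $S_e$ and the value $e_{n-1}$, placing $\xi_e$ in the initial $\sigma$-algebra, and continue down to $e_1$. We obtain the bound
\[
q^n\Big(\sum_{e_1<\dots<e_n}c_{e_1}^2\cdots c_{e_n}^2\|Y_\bb\|_{L^q}^2\Big)^{1/2}.
\]
These weights have total mass at most $1$. Use \eqref{one} and sum over the surjections.
\end{proof}

By (A2), interpolation and \eqref{one}, we have $\EEE\|\varphi_a(\cdot,\xi_a)\|_{H^s}^2\lesssim|a|^{2s}$. Hence $\phi_N^\omega\to\phi^\omega$ in $H^s$ almost surely, by martingale convergence. We also recall a consequence of Chebyshev's inequality:
\begin{equation}\label{tail}
\|Y\|_{L^q(\Omega)}\leq Aq^n\ \text{ for all }q\geq Q\quad\Longrightarrow\quad\PPP(|Y|>\tau A)\leq Ce^{-c\tau^{1/n}}\ \text{ for }\tau>0,
\end{equation}
where $C,c>0$ depend only on $n$ and $Q$.

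\section{Function spaces}

We treat the local and the global problem together.

\smallskip
\noindent\textbf{Case L:} $I=[-1,1]$ and $2^*=2$, for a general system \eqref{SYS}.

\noindent\textbf{Case G:} $I=\RRR$, $X=\RRR^d$ with $d\geq3$, $L=i\Delta$, $F(z)=O(|z|^3)$ near $0$, and $2^*=\frac{2d}{d-2}$.
\smallskip

\begin{definition}
A \emph{field} is a function $v(x,\xi')$ that is a polynomial in finitely many of the $\xi'_a$, with coefficients in $H^\infty(X)$. We set
\[
|v|_*(x)=\|v(x,\cdot)\|_{L^2(\Omega')},
\]
and every Lebesgue norm of a field is by definition the norm of $|v|_*$. For time dependent fields on $I\times X$ we set
\[
\|y\|_\cY=\|y\|_{L^\infty_tL^\infty_x}+\|y\|_{L^2_tL^\infty_x},\qquad
\|y\|_\cE=\|y\|_{L^\infty_tL^2_x}+\|y\|_{L^2_tL^{2^*}_x},\qquad
\|y\|_{\cE^m}=\sum_{|\alpha|\leq m}\|\cD^\alpha y\|_\cE .
\]
\end{definition}

The $\varphi_a$ are fields of degree one. Ordinary functions are fields of degree zero, and on them $\cD_i=Z_i$. In general $\cD_i$ is the sum of $Z_i$ and a linear vector field in $\xi'$. Thus $\cD_i$ obeys the Leibniz rule, does not raise the degree, and commutes with $e^{tL}$.

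\begin{prop}\label{Spaces}
The following hold.
\begin{enumerate}
\item[(a)] Scalar fields satisfy $|v_1\cdots v_n|_*\lesssim|v_1|_*\cdots|v_n|_*$ pointwise, with a constant that depends only on $n$ and the degrees.
\item[(b)] Let $V(t,x)$ be a matrix, independent of $\xi'$, with $\|V\|_{L^1_tL^\infty_x}\lesssim1$. If $\partial_ty=Ly+Vy+f$, then
\[
\|y\|_\cE\lesssim\|y(0)\|_{L^2}+\|f\|_{L^1_tL^2_x}.
\]
\item[(c)] If $m\geq D$ and $\vartheta=\frac D{2m}$, then $\|y\|_\cY\lesssim\|y\|_\cE^{1-\vartheta}\|y\|_{\cE^m}^\vartheta$. In particular $\|y\|_\cY\lesssim\|y\|_{\cE^D}$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows from H\"older's inequality and \eqref{hyp}.

In (b), the $L^\infty_tL^2_x$ bound follows from Gronwall's inequality in $L^2(X\times\Omega')$. This settles Case L. In Case G we also have the endpoint Strichartz estimate $\|e^{it\Delta}v\|_{L^2_tL^{2^*}_x}\lesssim\|v\|_{L^2}$ \cite{KT}. It extends to fields by Minkowski's inequality, and we insert it in Duhamel's formula.

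For (c), fix $o\in X$ and lift a field $v$ to the function
\[
v^\sharp:G\to L^2(\Omega'),\qquad v^\sharp(\gamma)(\xi')=v(\gamma o,\pi(\gamma)\xi').
\]
Since $\pi$ preserves the Gaussian measure, $\|v^\sharp(\gamma)\|_{L^2(\Omega')}=|v|_*(\gamma o)$. The map $\gamma\mapsto\gamma o$ sends Haar measure to a multiple of the volume measure. By \eqref{cov}, $(\cD_iv)^\sharp$ is the derivative of $v^\sharp$ along the right invariant vector field generated by $Z_i$, and these vector fields form a frame on $G$. Apply the scalar Gagliardo-Nirenberg inequality on $G$ to the inner product of $v^\sharp$ with an arbitrary unit vector. For $q\in\{2,2^*\}$ we get
\[
\|v\|_{L^\infty}\lesssim\|v\|_{L^q}^{1-\frac D{qm}}\Big(\sum_{|\alpha|\leq m}\|\cD^\alpha v\|_{L^q}\Big)^{\frac D{qm}}.
\]
The exponent $\frac D{qm}$ may be increased to $\vartheta$. H\"older's inequality in time finishes the proof.
\end{proof}

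In the probabilistic step we use a norm with finite exponents. For $2^*\leq Q<\infty$ let
\[
\|y\|_{\cY_Q}=\|y\|_{L^Q_tL^Q_x}+\|y\|_{L^2_tL^Q_x}.
\]
H\"older's inequality gives
\begin{equation}\label{YQ1}
\|y\|_{\cY_Q}\lesssim\|y\|_\cY+\|y\|_\cE .
\end{equation}
Conversely, compare $|y|_*$ with its averages over balls of radius $\varrho\leq1$, in space-time and in space. This gives
\begin{equation}\label{YQ2}
\|y\|_\cY\lesssim\varrho^{-\frac{d+1}Q}\|y\|_{\cY_Q}+\varrho\big(\|\nabla_xy\|_\cY+\|\partial_ty\|_{L^\infty_tL^\infty_x}\big).
\end{equation}

\section{Auxiliary lemmata and notations}

Given $0<\sigma<s$, choose $B\in(1,2]$ and $\eta\in(0,s/6]$ with $B\sigma<s-4\eta$. Put $\beta=D(D+1)$. Then choose integers $J$ and $M>\sigma$, in this order, such that
\begin{equation}\label{par}
(B-1)\eta J\geq2\beta+s,\qquad M\geq2DJ+\nu,\qquad B\sigma\Big(1+\frac DM\Big)<(s-4\eta)\Big(1-\frac\sigma M\Big).
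\end{equation}
All fields below have degree at most $2J$. Put $k_0=M+D+2J+3$. Constants may depend on these parameters, on $X$, $\kappa$ and the constants in Definition \ref{Adm}. They depend on $L$ and $F$ only through an upper bound for
\begin{equation}\label{unif}
\|L\|_{H^\nu\to L^2}+\|F\|_{C^{k_0}(\{|z|\leq1\})}.
\end{equation}

For $\psi\in H^\infty$, let $\Phi(\psi)$ be the solution of \eqref{SYS} in $C(I;H^\infty)\cap\cY$ with datum $\psi$, when it exists. The next lemma is the classical smooth theory.

\begin{lem}\label{Smooth}
Suppose $\|\Phi(\psi)\|_\cY\leq1$ and $\|\Phi(\tilde\psi)\|_\cY\leq1$. Then for $m\leq M+D$,
\begin{equation}\label{tame}
\|\Phi(\psi)\|_{\cE^m}\lesssim\|\psi\|_{H^m},\qquad\|\Phi(\psi)-\Phi(\tilde\psi)\|_\cE\lesssim\|\psi-\tilde\psi\|_{L^2}.
\end{equation}
The first bound holds for all larger $m$ too, with constants depending on $m$ and $F$. For each $m\geq2D$, the map $\Phi$ extends to a smooth map from an $H^m$-neighbourhood of $\psi$ into $\cE^m$.
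\end{lem}
\begin{proof}
For real $m\geq0$ and $|u|\leq1$, Moser's inequality \cite[Chapter 13]{T} states that $\|F(u)\|_{H^m}\lesssim\|u\|_{H^m}$. In Case G we apply it to $\tau^{-3}F(\tau\,\cdot)$ and $u/\tau$, where $\tau=\|u\|_{L^\infty}$, and gain a factor $\tau^2$. So in both cases
\begin{equation}\label{moser}
\|F(u(t))\|_{H^m}\lesssim\zeta(t)\|u(t)\|_{H^m},\qquad\|\zeta\|_{L^1(I)}\leq2,
\end{equation}
whenever $\|u\|_\cY\leq1$. Gronwall's inequality and Proposition \ref{Spaces}(b) give the first bound. The difference of two solutions solves a linear equation to which Proposition \ref{Spaces}(b) applies, and this gives the second.

The map $u\mapsto F(u)$ is smooth from $\cE^m$ to $L^1_tH^m$. In Case G one sees this by writing $F$ as a sum of cubic monomials times smooth functions. At $u=\Phi(\psi)$ we have $F'(u)\in L^1_tW^{m,\infty}$, so the linearized equation is uniquely solvable in $\cE^m$. The implicit function theorem gives the last claim.
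\end{proof}

Let $\bv=(v_1,\dots,v_j)$ be a tuple of fields of degree at most one. Define
\[
T_\psi[\bv](\xi')=d^j\Phi(\psi)\big[v_1(\cdot,\xi'),\dots,v_j(\cdot,\xi')\big],\qquad T_\psi[\emptyset]=\Phi(\psi).
\]
This is a time dependent field of degree at most $j$. With $u=\Phi(\psi)$ and $j\geq1$, it solves
\begin{equation}\label{var}
\big(\partial_t-L-F'(u)\big)T_\psi[\bv]=\sum_{n\geq2}\ \sum_{\{S_1,\dots,S_n\}}F^{(n)}(u)\big(T_\psi[\bv_{S_1}],\dots,T_\psi[\bv_{S_n}]\big).
\end{equation}
The inner sum runs over the partitions of $\{1,\dots,j\}$ into $n$ nonempty sets. The initial value is $v_1$ if $j=1$ and $0$ otherwise.

\begin{definition}
Let $N\geq1$. A datum $\psi\in H^\infty$ is \emph{$N$-regular} if $\|\Phi(\psi)\|_\cY\leq1$ and $\|\psi\|_{H^m}\leq N^m$ for all integers $0\leq m\leq M+D$. We put
\[
\Lambda=N^{D+1},\qquad\|v\|_{(N)}=\sum_{|\alpha|\leq M}\Lambda^{-|\alpha|}\|\cD^\alpha v\|_{L^2}.
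\]
\end{definition}

Note that $\Lambda^D=N^\beta$. By (A2), $\|\varphi_a\|_{(N)}\lesssim1$ for every $a$ and $N$, even when $|a|$ is much larger than $N$. This is the only use of the symmetry of the data.

\begin{lem}\label{Crude}
Let $\psi$ be $N$-regular. For $1\leq j\leq2J$ and $|\alpha|\leq M$,
\begin{equation}\label{crude}
\|\cD^\alpha T_\psi[\bv]\|_\cE\lesssim\Lambda^{|\alpha|+D(j-1)}\prod_{i=1}^j\|v_i\|_{(N)}.
\end{equation}
In particular $\|T_\psi[\bv]\|_\cY\lesssim N^{\beta j}\prod_i\|v_i\|_{(N)}$.
\end{lem}
\begin{proof}
Let $u=\Phi(\psi)$. For $1\leq|\alpha|\leq M$, Proposition \ref{Spaces}(c) and \eqref{tame} give
\[
\|Z^\alpha u\|_\cY\lesssim N^{|\alpha|+D}\leq\Lambda^{|\alpha|}.
\]
Also $\|u\|_\cY\leq1$. By the chain rule, for $|\alpha|\leq M$ and $1\leq n\leq2J$,
\begin{equation}\label{coef}
\big\|Z^\alpha\big(F^{(n)}(u)\big)\big\|_{L^{q_n}_tL^\infty_x}\lesssim\Lambda^{|\alpha|},\qquad q_1=1,\quad q_2=2,\quad q_n=\infty\ \ (n\geq3).
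\end{equation}
In Case G the time integrability comes from $|F^{(i)}(u)|\lesssim|u|^{3-i}$ for $i\leq3$. This provides at least $3-n$ factors in $L^2_tL^\infty_x$ in each term of the chain rule.

Normalize $\|v_i\|_{(N)}=1$. We argue by induction on $j$ and, for fixed $j$, on $|\alpha|$. Apply $\cD^\alpha$ to \eqref{var}. Then $(\partial_t-L-F'(u))\cD^\alpha T_\psi[\bv]$ is a sum of terms
\[
Z^{\alpha_0}\big(F^{(n)}(u)\big)\big(\cD^{\alpha_1}T_\psi[\bv_{S_1}],\dots,\cD^{\alpha_n}T_\psi[\bv_{S_n}]\big),\qquad\sum_{i=0}^n|\alpha_i|=|\alpha|,
\]
in which either $n\geq2$, or $n=1$ and $|\alpha_0|\geq1$. The induction hypothesis thus applies to every factor.

Among the $n$ arguments, place one with the most derivatives in $L^\infty_tL^2_x$. The others have at most $M/2\leq M-D$ derivatives. We place them in $\cY$, each at the cost $\Lambda^D$, by Proposition \ref{Spaces}(c). By Proposition \ref{Spaces}(a) and \eqref{coef}, the term lies in $L^1_tL^2_x$, and its norm is bounded by a constant times $\Lambda$ to the power
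\[
|\alpha|+D\sum_{i=1}^n(\#S_i-1)+D(n-1)=|\alpha|+D(j-1).
\]
Proposition \ref{Spaces}(b) gives \eqref{crude}, and Proposition \ref{Spaces}(c) gives the last claim.
\end{proof}

\section{Estimate for the derivatives of the flow}

Lemma \ref{Crude} loses $N^\beta$ at every order. The next proposition shows that, once the first $J$ orders are under control, a single such loss covers the next $J$ orders. For a weight $w$ on a family of fields we write $w(\bv)=\prod_iw(v_i)$.

\begin{prop}\label{Double}
Let $\psi$ be $N$-regular. Let $\cV$ be a family of fields of degree at most one with $\|v\|_{(N)}\lesssim1$, and let $w\geq1$ be a weight on $\cV$. Assume that
\[
\|T_\psi[\bv]\|_\cY\leq w(\bv)\qquad\text{for all }\bv\in\cV^j,\ 1\leq j\leq J.
\]
Then for all $\bv\in\cV^j$ with $1\leq j\leq2J$,
\[
\|T_\psi[\bv]\|_\cE\lesssim w(\bv),\qquad\|T_\psi[\bv]\|_\cY\lesssim N^\beta w(\bv).
\]
\end{prop}
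\begin{proof}
We prove the first bound by induction on $j$. For $j=1$ it follows from Proposition \ref{Spaces}(b) and \eqref{coef}. Let $2\leq j\leq2J$. In each partition in \eqref{var}, every set other than a largest one has at most $J$ elements. We place the factor of that largest set in $L^\infty_tL^2_x$, using the induction hypothesis. We place the other factors in $\cY$, using the assumption. By Proposition \ref{Spaces}(a) and \eqref{coef}, the right side of \eqref{var} is $O(w(\bv))$ in $L^1_tL^2_x$. Proposition \ref{Spaces}(b) gives the first bound.

By Lemma \ref{Crude} and \eqref{par}, $\|T_\psi[\bv]\|_{\cE^M}\lesssim\Lambda^{M+2DJ}\leq\Lambda^{2M}$. Proposition \ref{Spaces}(c) with $m=M$ now gives
\[
\|T_\psi[\bv]\|_\cY\lesssim w(\bv)^{1-\frac D{2M}}\Lambda^D\leq N^\beta w(\bv).\qedhere
\]
\end{proof}

We can now state the property that is propagated from scale to scale.

\begin{definition}
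A datum $\psi$ is \emph{$N$-flat on $\cA'\subset\cA$} if
\[
\|T_\psi[\varphi_{a_1},\dots,\varphi_{a_j}]\|_\cY\leq\prod_{i=1}^j(N|a_i|)^\eta\qquad\text{for all }1\leq j\leq J\text{ and }a_1,\dots,a_j\in\cA'.
\]
Repeated indices are allowed.
\end{definition}

\begin{prop}\label{Step}
There are $K_0,C_0\geq1$ and $r>0$ with the following property. Let $K\geq K_0$, $N=K^B$ and $\lambda=K^{4\eta-s}$. Let $\psi\in H^\infty$ be a deterministic datum which is $K$-flat on $\cA'$ and satisfies
\[
\|\Phi(\psi)\|_\cY\leq\tfrac12,\qquad\|\psi\|_{H^m}\leq\tfrac12K^m\quad(0\leq m\leq M+D).
\]
Let $\cB\subset\{b\in\cA':|b|\leq N\}$ satisfy $\|c\|_{\ell^2(\cB)}\leq K^{-s}$, and put $h=\sum_{b\in\cB}c_b\varphi_b(\cdot,\xi_b)$. Then with probability at least $1-e^{-K^r}$, the solution $\Phi(\psi+h)$ exists,
\begin{equation}\label{incr}
\|h\|_{H^m}\leq\lambda N^m\quad(0\leq m\leq M+D),\qquad\|\Phi(\psi+h)-\Phi(\psi)\|_\cY\leq C_0\lambda,
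\end{equation}
and $\psi+h$ is $N$-flat on $\cA'\setminus\cB$.
\end{prop}
\begin{proof}
Call an event \emph{likely} if its complement has probability at most $Ce^{-K^c}$ for some fixed $C,c>0$. An intersection of $K^{O(1)}$ likely events is likely.

\step{1}{the size of the block}
By (A2) and Lemma \ref{Khin} with $l=1$ and $\fH=H^m$,
\[
\|h\|_{L^q(\Omega;H^m)}\lesssim q^{3/2}K^{-s}N^m .
\]
By \eqref{tail}, the first bound in \eqref{incr} is likely, and we work on this event. Put $\hat h=h/\lambda$. For fixed $\omega$ this is a field of degree zero, and $\|\hat h\|_{(N)}\lesssim1$.

Set $C_1=(\beta J+1)/\eta$ and consider the finite family
\[
\cV=\{\hat h\}\cup\{\varphi_a:a\in\cA'\setminus\cB,\ |a|\leq N^{C_1}\},\qquad w(\hat h)=1,\quad w(\varphi_a)=(K|a|)^\eta .
\]

\step{2}{the derivatives at $\psi$}
Let $\Theta_n=1$ for $n\leq J$ and $\Theta_n=K^\beta$ for $J<n\leq2J$. We claim that it is likely that
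\begin{equation}\label{base}
\|T_\psi[\bv]\|_\cY\lesssim\Theta_nw(\bv)\qquad\text{for all }\bv\in\cV^n,\ 1\leq n\leq2J.
\end{equation}
By (A1) there are $K^{O(1)}$ tuples, so we may fix one. The datum $\psi$ is $K$-regular and $K$-flat on $\cA'$. Proposition \ref{Double}, at scale $K$, therefore gives
\begin{equation}\label{atoms}
\|T_\psi[\varphi_{e_1},\dots,\varphi_{e_n}]\|_\cY+\|T_\psi[\varphi_{e_1},\dots,\varphi_{e_n}]\|_\cE\lesssim\Theta_n\prod_{i=1}^n(K|e_i|)^\eta
\end{equation}
for all $e_1,\dots,e_n\in\cA'$. This proves \eqref{base} if $\hat h$ does not occur in $\bv$.

Otherwise, by symmetry, $\bv$ consists of a tuple $\varphi_\ba=(\varphi_{a_1},\dots,\varphi_{a_{n-l}})$ followed by $l\geq1$ copies of $\hat h$. Put $y=T_\psi[\bv]$ and $W=\Theta_nw(\bv)\geq1$. By multilinearity,
\[
y=\lambda^{-l}\sum_{\bb\in\cB^l}c_{b_1}\cdots c_{b_l}\,T_\psi\big[\varphi_\ba,\varphi_{b_1}(\cdot,\xi_{b_1}),\dots,\varphi_{b_l}(\cdot,\xi_{b_l})\big].
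\]
Fix $(t,x)$ and apply Lemma \ref{Khin} with $\fH=L^2(\prod_{a\notin\cB}V_a;\RRR^\kappa)$. No $a_i$ belongs to $\cB$. So when each $\xi_b$ is replaced by $\xi'_b$, the $L^2(\Omega';\fH)$ norm of the term indexed by $\bb$ is exactly $|T_\psi[\varphi_\ba,\varphi_\bb]|_*(t,x)$. Thus
\[
\big\||y|_*(t,x)\big\|_{L^q(\Omega)}\lesssim q^{3l/2}\lambda^{-l}K^{-sl}\Big(\sum_\bb m_\bb\,|T_\psi[\varphi_\ba,\varphi_\bb]|_*^2(t,x)\Big)^{1/2}.
\]
For $b\in\cB$ we have $(K|b|)^\eta\leq K^{3\eta}$. Take the $\cY_Q$ norm, with $Q$ to be chosen, and use Minkowski's inequality, \eqref{YQ1} and \eqref{atoms}. For $q\geq Q$ we get
\[
\big\|\|y\|_{\cY_Q}\big\|_{L^q(\Omega)}\lesssim q^{3l/2}\lambda^{-l}K^{-sl}K^{3\eta l}W=q^{3l/2}K^{-\eta l}W .
\]
By \eqref{tail}, it is likely that
\begin{equation}\label{LQ}
\|y\|_{\cY_Q}\leq K^{-\eta/2}W .
\end{equation}

To pass to $\cY$ we need a rough bound on the ordinary derivatives of $y$. Freeze $\xi'$ and apply Lemma \ref{Crude} at scale $N$ to the ordinary functions $\varphi_{a_i}(\cdot,\xi')$ and $\hat h$. Since $M\geq\nu+D+1$, Sobolev embedding and \eqref{var} bound $\|\nabla_xy(\xi')\|_\cY+\|\partial_ty(\xi')\|_{L^\infty_tL^\infty_x}$ by
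\[
N^{O(1)}\prod_i\|\varphi_{a_i}(\cdot,\xi')\|_{H^M}.
\]
Now take the $L^2(\Omega')$ norm and use Minkowski's inequality, \eqref{hyp}, (A2) and $|a_i|\leq N^{C_1}$. We find
\[
\|\nabla_xy\|_\cY+\|\partial_ty\|_{L^\infty_tL^\infty_x}\lesssim N^{C_2},
\]
where $C_2$ does not depend on $Q$. Choose $Q\geq2^*$ with $2C_2(d+1)/Q\leq\eta/2$. Then \eqref{YQ2} with $\varrho=N^{-C_2}$, together with \eqref{LQ}, gives $\|y\|_\cY\lesssim W$. This proves \eqref{base}. The rest of the proof is deterministic.

\step{3}{Taylor expansion}
Let $\mu=(N/K)^\eta$. From $B\leq2$, $6\eta\leq s$ and \eqref{par} we have
\begin{equation}\label{mu}
\lambda\leq\mu^{-2},\qquad N^\beta\mu^{-J}\leq\lambda .
\end{equation}
Put $\psi_\theta=\psi+\theta h$. Say that $\theta\in[0,1]$ is \emph{good} if $\Phi(\psi_\theta)$ exists and
\begin{equation}\label{boot}
\|T_{\psi_\theta}[\bv]\|_\cY\leq\mu^nw(\bv)\qquad\text{for all }\bv\in\cV^n,\ 0\leq n\leq J.
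\end{equation}
For $n=0$ this means $\|\Phi(\psi_\theta)\|_\cY\leq1$. By \eqref{base}, $\theta=0$ is good when $K_0$ is large.

Suppose that all points of $[0,\theta]$ are good. For $\theta'\leq\theta$ the datum $\psi_{\theta'}$ is $N$-regular. Proposition \ref{Double}, at scale $N$ and with the weight $\mu w$, gives
\begin{equation}\label{rem}
\|T_{\psi_{\theta'}}[\bv]\|_\cY\lesssim N^\beta\mu^nw(\bv)\qquad\text{for all }\bv\in\cV^n,\ 1\leq n\leq2J.
\end{equation}
Let $\bv\in\cV^n$ with $0\leq n\leq J$, and write $(\bv,\hat h^i)$ for $\bv$ followed by $i$ copies of $\hat h$. Taylor's formula gives
\[
\|T_{\psi_\theta}[\bv]-T_\psi[\bv]\|_\cY\leq\sum_{i=1}^{J-1}\lambda^i\|T_\psi[\bv,\hat h^i]\|_\cY+\lambda^J\sup_{\theta'\leq\theta}\|T_{\psi_{\theta'}}[\bv,\hat h^J]\|_\cY .
\]
There are three kinds of terms.
\begin{itemize}
\item If $n+i\leq J$, then by \eqref{base} the $i$-th term is $\lesssim\lambda w(\bv)$.
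\item If $n+i>J$, then by \eqref{base} and \eqref{mu} it is
\[
\lesssim\mu^{-i}K^\beta w(\bv)\leq\mu^{n-J}N^\beta w(\bv)\leq\lambda\mu^nw(\bv).
\]
\item By \eqref{rem} and \eqref{mu}, the remainder is
\[
\lesssim\mu^{-2J}N^\beta\mu^{n+J}w(\bv)\leq\lambda\mu^nw(\bv).
\]
\end{itemize}
Therefore
\begin{equation}\label{gain}
\|T_{\psi_\theta}[\bv]-T_\psi[\bv]\|_\cY\leq C_0\lambda\mu^nw(\bv).
\end{equation}
For $1\leq n\leq J$ we have $\|T_\psi[\bv]\|_\cY\lesssim w(\bv)$, and for $n=0$ we have $\|\Phi(\psi)\|_\cY\leq\frac12$. So if $K_0$ is large, \eqref{boot} holds at $\theta$ with an extra factor $\frac34$ on the right.

There are finitely many tuples, so by Lemma \ref{Smooth} all points near $\theta$ are good as well. A limit of good points is also good. Indeed, by \eqref{tame} and interpolation the corresponding solutions converge in every $\cE^m$, and Lemma \ref{Smooth} applies at the limit. Hence every $\theta\in[0,1]$ is good.

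Taking $\theta=1$ and $n=0$ in \eqref{gain} gives the second bound in \eqref{incr}. Since $\mu w(\varphi_a)=(N|a|)^\eta$, the bound \eqref{boot} at $\theta=1$ is the required flatness for the tuples with all $|a_i|\leq N^{C_1}$.

\step{4}{very high directions}
Suppose that $j\leq J$ and that some $|a_i|$ exceeds $N^{C_1}$. The datum $\psi+h$ is $N$-regular, so Lemma \ref{Crude} gives
\[
\|T_{\psi+h}[\varphi_{a_1},\dots,\varphi_{a_j}]\|_\cY\leq CN^{\beta J}\leq N^{C_1\eta}\leq\prod_{i=1}^j(N|a_i|)^\eta
\]
when $K_0$ is large. Thus $\psi+h$ is $N$-flat on all of $\cA'\setminus\cB$.
\end{proof}

\section{Proof of Theorems \ref{Gen}, \ref{Main} and \ref{Scat}}

We first treat small data on the interval $I$.

\begin{prop}\label{Small}
In Case L and in Case G there are $\varepsilon_0,r>0$ with the following property. If $\|c\|_s\leq\varepsilon\leq\varepsilon_0$, then with probability at least $1-e^{-1/\varepsilon^r}$ the conclusions \textup{(i)--(iii)} hold for \eqref{SYS} on $I$, and $F(u)\in L^1(I;H^s)$. The numbers $\varepsilon_0$ and $r$ depend on $L$ and $F$ only through $\nu$ and a bound for \eqref{unif}.
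\end{prop}
\begin{proof}
Put
\[
N_0=\varepsilon^{-1/s},\qquad N_{k+1}=N_k^B,\qquad\lambda_k=N_k^{4\eta-s}.
\]
Let $\cA_0=\cA$ and $\cA_k=\{a:|a|>N_k\}$ for $k\geq1$. Then $\|c\|_{\ell^2(\cA_k)}\leq N_k^{-s}$ for all $k\geq0$. Let $\psi_k=\sum_{a\notin\cA_k}c_a\varphi_a(\cdot,\xi_a)$, so that $\psi_0=0$. Take $\varepsilon_0$ so small that $N_0\geq K_0$ and $C_0\sum_k\lambda_k\leq\frac12$.

Let $(\mathrm H_k)$ be the statement that $\psi_k$ is $N_k$-flat on $\cA_k$ and
\[
\|\Phi(\psi_k)\|_\cY\leq C_0\sum_{i<k}\lambda_i,\qquad\|\psi_k\|_{H^m}\leq N_k^m\sum_{i<k}\lambda_i\quad(0\leq m\leq M+D).
\]
The zero datum is $1$-regular. By Lemma \ref{Crude}, its derivatives of order at most $J$ in the directions $\varphi_a$ are $O(1)$ in $\cY$. So $(\mathrm H_0)$ holds if $\varepsilon_0$ is small.

Assume $(\mathrm H_k)$ and condition on $(\xi_a)_{a\notin\cA_k}$. Then $\psi_k$ is deterministic, and the remaining $\xi_a$ keep their law. Apply Proposition \ref{Step} with $K=N_k$, $\cA'=\cA_k$, and each of the sets
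\[
\cB=\{b\in\cA_k:|b|\leq N'\},\qquad N'\leq N_{k+1}.
\]
By (A1) there are $O(N_{k+1}^d)$ such sets. The choice $N'=N_{k+1}$ gives $(\mathrm H_{k+1})$. The probability that some application fails, for some $k$, is at most
\[
C\sum_kN_{k+1}^de^{-N_k^r}\leq e^{-1/\varepsilon^{r'}}
\]
for some $r'>0$, if $\varepsilon_0$ is small. We work outside this event, and assume also that $\phi_N^\omega\to\phi^\omega$ in $H^s$.

Every partial sum $\phi_N^\omega$ equals $\psi_k+h$ for one of the blocks $h$ just considered. Hence $u_N=\Phi(\phi_N^\omega)$ exists and $\|u_N\|_\cY\leq1$. By \eqref{incr}, \eqref{tame} and Sobolev embedding,
\[
\|u_N-\Phi(\psi_k)\|_\cY\lesssim\lambda_k,\qquad\|u_N-\Phi(\psi_k)\|_{L^\infty_tC^M}\lesssim N_{k+1}^{M+D}.
\]
Interpolating, we get
\[
\|u_N-\Phi(\psi_k)\|_{L^\infty_tC^\sigma}\lesssim N_k^{-(s-4\eta)(1-\sigma/M)+B\sigma(1+D/M)}.
\]
The exponent is negative by \eqref{par}, so these bounds are summable in $k$. Therefore $u_N$ converges in $\cY$ and in $C(I;C^\sigma)$. By \eqref{tame} it also converges in $C(I;L^2)$. The limit $u$ satisfies Duhamel's formula, and $\|u\|_\cY\leq1$.

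By \eqref{moser} with $m=s$ and Gronwall's inequality, $u_N$ is bounded in $L^\infty_tH^s$. Hence $u\in L^\infty_tH^s$, and \eqref{moser} gives $F(u)\in L^1_tH^s$. Duhamel's formula then shows that $u\in C(I;H^s)$. This proves (i) and (iii).

Finally, two solutions in $L^\infty_t(L^2\cap L^\infty)$ take values in a bounded set, on which $F$ is Lipschitz. If they have the same datum, Gronwall's inequality in $L^2$ shows that they coincide. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gen}]
For $R\geq1$ define
\[
\delta(R)=\Big(1+\max_{1\leq j\leq k_0}R^{j-1}\sup_{|z|\leq R}|F^{(j)}(z)|\Big)^{-1}.
\]
Let $0<\delta\leq\delta(R)$. A function $u$ solves \eqref{SYS} on $[-\delta,\delta]$ exactly when $R^{-1}u(\delta t)$ solves, on $[-1,1]$, the system with
\[
\tilde L=\delta L,\qquad\tilde F(z)=\delta R^{-1}F(Rz).
\]
For this system \eqref{unif} is bounded independently of $R$ and $\delta$, and the coefficients of the datum are $c_a/R$. Apply Proposition \ref{Small} in Case L with $\varepsilon=(1+\|c\|_s)/R$. For large $R$, the conclusions (i)--(iii) hold on $[-\delta,\delta]$ outside an event of probability at most
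\[
\exp\Big(-\big(R/(1+\|c\|_s)\big)^r\Big).
\]
Letting $R\to\infty$ gives the almost sure statement. If $F$ is a polynomial of degree $p$, then $\delta(R)\geq R^{-p}$ for large $R$. Taking $R=\delta^{-1/p}$ gives the stated probability, with a smaller $r$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Scat}]
Take $\kappa=2$, $L=i\Delta$ and $F(z)=-i\rho|z|^{p-1}z$, which is a polynomial on $\RRR^2$. By Lemma \ref{Ex}, Theorem \ref{Main} is a special case of Theorem \ref{Gen}. Theorem \ref{Scat} follows from Proposition \ref{Small} in Case G. There $F(u)\in L^1(\RRR;H^s)$, so Duhamel's formula shows that $e^{-it\Delta}u(t)$ converges in $H^s$ as $t\to\pm\infty$.
\end{proof}

\section{Failure of the analog result for $s<0$}

\begin{proof}[Proof of Theorem \ref{Sharp}]
Let $A_j=2^{j^2}$ and $R_j=2^{j^3}$, and put
\[
\phi=\sum_{j\geq1}A_j\big(e^{iR_jx_1}+e^{iR_jx_2}+e^{iR_j(x_1+x_2)}\big).
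\]
Then $\phi\in H^s$ for every $s<0$. Let $g_j^{(1)},g_j^{(2)},g_j^{(3)}$ be the Gaussians attached to the three modes of the $j$-th block, in the order written. The partial sum $f_j=\phi^\omega_{2R_j}$ consists of the first $j$ blocks.

Let $\|f\|_W=\sum_n|\widehat f(n)|$. This is an algebra norm, and it is preserved by $e^{it\Delta}$. Since $\sum_j\EEE\|f_{j-1}\|_W/A_j<\infty$, almost surely $\|f_{j-1}\|_W=o(A_j)$. By independence, almost surely there are infinitely many $j$ with $1\leq|g_j^{(i)}|\leq2$ for $i=1,2,3$. We consider only such $j$, large enough that $\|f_j\|_W\leq7A_j$.

Let $t_j=\tau A_j^{-2}$, where $\tau>0$ is a small absolute constant, and let $z=e^{it\Delta}f_j$. Picard iteration in $W$ shows that the solution $u$ with datum $f_j$ exists on $[0,t_j]$, and that
\[
\Big\|u(t_j)-z(t_j)+i\rho\int_0^{t_j}e^{i(t_j-t)\Delta}\big(|z|^2z\big)(t)\,dt\Big\|_W\leq C\tau^2A_j .
\]
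We compute the zero mode. That of $z$ vanishes. The terms of the integral that contain a factor from an earlier block contribute $o(A_j)$. Within the $j$-th block, the relation $n_1-n_2+n_3=0$ has exactly two solutions. In both, $n_1$ and $n_3$ are the first two modes and $n_2$ is the third. They are resonant, because $n_1\cdot n_3=0$. So they contribute
\[
2t_jA_j^3\,g_j^{(1)}g_j^{(2)}\overline{g_j^{(3)}},
\]
which has modulus at least $2\tau A_j$. Fix $\tau$ with $C\tau\leq\frac12$. Then $|\widehat u(t_j,0)|\geq\tau A_j$ for all large $j$ under consideration. Since $t_j\to0$ and $A_j\to\infty$, the theorem follows with $N_j=2R_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BOP} \'A.~B\'enyi, T.~Oh and O.~Pocovnicu, \emph{On the probabilistic Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\RRR^d$, $d\geq3$}, Trans. Amer. Math. Soc. Ser. B \textbf{2} (2015).

\bibitem{BOP2} \'A.~B\'enyi, T.~Oh and O.~Pocovnicu, \emph{Higher order expansions for the probabilistic local Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\RRR^3$}, Trans. Amer. Math. Soc. Ser. B \textbf{6} (2019).

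\bibitem{B96} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{176} (1996).

\bibitem{Br} B.~Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).

\bibitem{Bu} D.~L.~Burkholder, \emph{Sharp inequalities for martingales and stochastic integrals}, Ast\'erisque \textbf{157--158} (1988).

\bibitem{BCST} N.~Burq, N.~Camps, C.~Sun and N.~Tzvetkov, \emph{Probabilistic well-posedness for the nonlinear Schr\"odinger equation on the $2d$ sphere I: positive regularities}, arXiv:2404.18229.

\bibitem{BL} N.~Burq and G.~Lebeau, \emph{Injections de Sobolev probabilistes et applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem{BT} N.~Burq and N.~Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. \textbf{173} (2008).

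\bibitem{CFU} J.-B.~Casteras, J.~F\"oldes and G.~Uraltsev, \emph{Higher order expansion for the probabilistic local well-posedness theory for a cubic nonlinear Schr\"odinger equation}, arXiv:2401.08872.

\bibitem{CW} T.~Cazenave and F.~Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990).

\bibitem{CCT} M.~Christ, J.~Colliander and T.~Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{DIP} Y.~Deng, A.~D.~Ionescu and F.~Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, II: propagation of randomness}, preprint (2025).

\bibitem{DNY1} Y.~Deng, A.~R.~Nahmod and H.~Yue, \emph{Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. \textbf{200} (2024).

\bibitem{DNY2} Y.~Deng, A.~R.~Nahmod and H.~Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. \textbf{228} (2022).

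\bibitem{DLM} B.~Dodson, J.~L\"uhrmann and D.~Mendelson, \emph{Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger equation}, Adv. Math. \textbf{347} (2019).

\bibitem{J} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{JMR} J.-L.~Joly, G.~M\'etivier and J.~Rauch, \emph{Coherent nonlinear waves and the Wiener algebra}, Ann. Inst. Fourier \textbf{44} (1994).

\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{L} Y.~Luo, \emph{Almost sure local well-posedness for the nonlinear Schr\"odinger equations on $\TTT^d$ with non-algebraic nonlinearity}, arXiv:2608.04643.

\bibitem{M} J.~Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1966).

\bibitem{NS} A.~R.~Nahmod and G.~Staffilani, \emph{Almost sure well-posedness for the periodic 3D quintic nonlinear Schr\"odinger equation below the energy space}, J. Eur. Math. Soc. \textbf{17} (2015).

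\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint (2026), github.com/openai/math.

\bibitem{SSW} J.~Shen, A.~Soffer and Y.~Wu, \emph{Almost sure well-posedness and scattering of the 3D cubic nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{397} (2023).

\bibitem{T} M.~E.~Taylor, \emph{Partial differential equations III: nonlinear equations}, 2nd ed., Springer, 2011.

\bibitem{Y} H.~Yue, \emph{Almost sure well-posedness for the cubic nonlinear Schr\"odinger equation in the super-critical regime on $\TTT^d$, $d\geq3$}, arXiv:1808.00657.

\end{thebibliography}

\end{document}
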